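\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lest}{\le_{\mathrm{st}}}
\newcommand{\precst}{\prec_{\mathrm{st}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Stochastic Ordering of Spectral Statistics\\ for Spiked Random Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By coupling random partitions, this paper proves exact comparison theorems for three non-null ensembles: non-central Wishart matrices, non-central $F$ matrices, and sample canonical correlations. The Gaussian data may be real or complex, and the dimensions and the number of spikes are arbitrary. We first show that raising any population root raises the whole vector of sample roots in the stochastic order. This proves the 1980 conjecture of Perlman and Olkin that every test with a monotone acceptance region has monotone power. In particular, it settles the question for Pillai's trace test. We then compare alternatives with the same total non-centrality. For Wishart matrices, majorization passes from the population roots to the sample roots. For $F$ matrices, the tests of Wilks and Pillai have Schur-concave power at every level, while Roy's test has Schur-convex power whenever the error degrees of freedom exceed the dimension. A single spike is therefore the least favorable alternative for the first two tests and the most favorable for the third. We give applications to multi-antenna channels, to multiple sample testing, and to tests of independence.
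\end{abstract}

\section{Introduction}

Invariant tests of a multivariate linear hypothesis, or of the independence of two Gaussian vectors, are functions of certain sample roots $x_1\ge\dots\ge x_p$. Four statistics are in standard use:
\begin{equation}\label{eq:four}
\underbrace{\textstyle\sum_k\ln(1+x_k)}_{\text{Wilks}},\qquad
\underbrace{\textstyle\sum_k x_k/(1+x_k)}_{\text{Pillai}},\qquad
\underbrace{\textstyle\sum_k x_k}_{\text{Lawley--Hotelling}},\qquad
\underbrace{x_1}_{\text{Roy}} .
\end{equation}
The first three are linear spectral statistics. The power of each test depends only on the population roots $\omega_1\ge\dots\ge\omega_p\ge0$, whose non-zero members are called spikes.

Much has been learned about this dependence in high-dimensional limits. Passemier, McKay and Chen \cite{PMC} used the Coulomb fluid method to compute the shift that one spike produces in a linear spectral statistic of a complex Wishart or $F$ matrix. They left the case of several spikes for future work. Limiting likelihood ratios and optimal linear statistics for various spiked models are found in \cite{OMH,JO,Dob}. Two more basic questions are not decided by such approximations. Does a stronger signal always give more power? And if the total signal $\sum_k\omega_k$ is fixed, is it easier to detect in one spike or spread over many?

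The first question dates from the 1960s. Das Gupta, Anderson and Mudholkar \cite{DAM} answered it for acceptance regions with a certain convexity property; see also \cite{AD} and \cite[Section 8.10]{And}. Their result covers the Wilks, Lawley--Hotelling and Roy tests, but not Pillai's. Perlman \cite{Per} treated Pillai's test for critical values at most one, whereas in high dimensions the critical value grows like $p$. Perlman and Olkin \cite{PO} used the FKG inequality to prove unbiasedness, and a partial monotonicity property, for every test that rejects for large values of a non-decreasing function of the roots. They conjectured that the power of every such test increases in each population root. Groeneboom and Truax \cite{GT} proved monotonicity along $\omega_1=\omega_2$ for $2\times2$ Wishart matrices. They also showed that the total positivity needed for this approach fails in general. Richards \cite{Ric} extended the negative result and found modified total positivity properties in the complex case. To our knowledge, the conjecture has remained open, even for Pillai's test.

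The second question has been studied mainly through tables and simulations \cite{Sch,PJ,Ols}. These suggest that Roy's test benefits from a concentrated signal, while the tests of Wilks and Pillai benefit from a diffuse one. The closest theorem we know is that of Eaton and Perlman \cite{EP}: the Roy and Lawley--Hotelling tests have power that is Schur-convex in $(\sqrt{\omega_k})$. That ordering never compares two different alternatives with the same total $\sum_k\omega_k$.

In this paper we answer both questions in every dimension. We prove the Perlman--Olkin conjecture, with strict inequality, for the linear hypothesis with known or unknown covariance and for the test of independence. We also prove the pattern seen in the numerical studies, at all significance levels. Both answers come from couplings of the entire spectrum, so they apply to whole classes of statistics at once.

We give one application for each model. The rank-one wireless channel studied in \cite{PMC} turns out to have the largest outage probability among all channels with the same line-of-sight power. The single-spike power formula obtained there for Wilks' test is the exact limiting worst-case power over alternatives of arbitrary rank. Finally, Pillai's test of independence has strictly increasing power in each canonical correlation.

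Our method is to read the zonal polynomial series of Constantine \cite{Con} and James \cite{Jam} as a two-stage experiment. The population roots generate a random partition, and the partition generates the sample roots. We show that each stage preserves order.

For the first stage we couple two copies of a Markov chain that removes boxes from a partition, with the transition probabilities of the Jack graph \cite{KOO}. In the complex case, the majorization statement for this stage is due to O'Donnell and Wright \cite{OW}, and the corresponding property of box removal to Bufetov and Gorin \cite{BG}. The componentwise statement is a discrete counterpart of the monotonicity of Dyson's Brownian motion in its initial condition \cite[Section 4.3]{AGZ}. For the second stage we show that adding a box changes a single beta variable in a suitable matrix model. We then exchange two parameters of that model and apply the FKG inequality to the spectrum of a Schur complement. A related exchange for the complex Gaussian corners process appears in \cite{PT}.

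\bigskip
{\em Notation.} We put $\beta=1$ for real data, $\beta=2$ for complex data, and $\theta=\beta/2$. A standard Gaussian matrix has independent centered real, or circular complex, Gaussian entries of variance one. For non-negative vectors with non-increasing entries, $|a|=\sum_k a_k$, and $a\le a'$ means $a_k\le a_k'$ for all $k$. Majorization, written $a\prec a'$, means that $|a|=|a'|$ and $\sum_{k\le j}a_k\le\sum_{k\le j}a'_k$ for all $j$. A function is Schur-convex if it is non-decreasing for $\prec$, and Schur-concave if it is non-increasing. For random vectors, $X\lest X'$ (or $X\precst X'$) means that they can be constructed on one probability space with $X\le X'$ (or $X\prec X'$) almost surely. These relations are transitive and pass to weak limits. The $i$th coordinate vector is $e_i$. The classical results we use are stated as (F1)--(F6) in Appendix \ref{app:facts}.

\section{Matrix Models and Eigenvalue Distributions}\label{sec:models}

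We study three models. The first two are the arbitrary-rank versions of Models B and C of \cite{PMC}, and we keep those labels. For Model A of that paper, the central Wishart matrix, monotonicity is immediate from Weyl's inequality.

\begin{itemize}
\item {\em Model B: Non-central Wishart.}\\
Let $\Z-\M$ be an $n\times m_1$ standard Gaussian matrix, with $\M$ deterministic, and put $\W_1=\Z\Z^\dag$. With $p=\min(n,m_1)$, the vectors $x$ and $\omega$ consist of the $p$ largest eigenvalues of $\W_1$ and $\M\M^\dag$.
\item {\em Model C: Non-central multivariate $F$.}\\
Take $\W_1$ and $\omega$ as above. Let $\W_2$ be an independent $n\times n$ central Wishart matrix with identity covariance and $m_2\ge n$ degrees of freedom. Now $x$ consists of the $p$ non-zero eigenvalues of $\W_1\W_2^{-1}$. An unknown common covariance reduces to this case by invariance. We put $N=m_1+m_2$.
\item {\em Model D: Canonical correlations.}\\
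We observe $N\ge n+m_1$ independent copies of a centered non-singular Gaussian vector, split into blocks of sizes $n$ and $m_1$. If $\rho_k$ and $\hat\rho_k$, $1\le k\le p$, are the population and sample canonical correlations, then $\omega_k=\rho_k^2/(1-\rho_k^2)$ and $x_k=\hat\rho_k^2/(1-\hat\rho_k^2)$.
\end{itemize}
In each model the roots are listed in decreasing order, and the law of $x$ depends only on $\omega$ and the dimensions.

Everything will be deduced from Model C, where we may assume $m_1\ge n$, so that $p=n$. Indeed, suppose $m_1<n$. Given $\Z$, the matrix $(\Z^\dag\W_2^{-1}\Z)^{-1}$ is Wishart with $N-n$ degrees of freedom and covariance $(\Z^\dag\Z)^{-1}$; see \cite[Theorem 3.2.11]{Mui}, whose proof also covers complex data. Hence the law of $x$ is unchanged when $(n,m_1,m_2)$ is replaced by $(m_1,n,N-n)$. This replacement preserves $N$ and $m_2-n$.

We use three equivalent coordinates for the sample roots, together with their tail sums:
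\[
x_k,\qquad b_k=\frac{x_k}{1+x_k},\qquad u_k=\ln(1+x_k),\qquad T_j(x)=\sum_{k\ge j}u_k .
\]
Write $T=(T_1,\dots,T_p)$. When $\omega=0$, the law $Q_0$ of $b$ has density proportional to
\[
\prod_{k}b_k^{\theta(m_1-n+1)-1}(1-b_k)^{\theta(m_2-n+1)-1}\prod_{j<k}(b_j-b_k)^\beta .
\]

A partition is an integer vector $\kappa_1\ge\dots\ge\kappa_n\ge0$, viewed as a diagram with $\kappa_i$ boxes in row $i$. Let $C_\kappa$ be the real or complex zonal polynomial, and put
\[
[c]_\kappa=\prod_i\bigl(c-\theta(i-1)\bigr)_{\kappa_i},\qquad \ell_i(\kappa)=\kappa_i+\theta(n-i),
\]
where $(c)_k$ is the rising factorial. The ${}_1F_1$ formula for the non-null density \cite{Con,Jam} (see also \cite[Section 10.4]{Mui}) says that the law of $b$ is
\begin{equation}\label{eq:mix}
\sum_\kappa \Pi_\omega(\kappa)\,Q_\kappa,\qquad
\Pi_\omega(\kappa)=e^{-\theta|\omega|}\frac{C_\kappa(\theta\omega)}{|\kappa|!},\qquad
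\frac{dQ_\kappa}{dQ_0}(b)=\frac{[\theta N]_\kappa}{[\theta m_1]_\kappa}\,\frac{C_\kappa(b)}{C_\kappa(1^n)} .
\end{equation}
By (F1), $\Pi_\omega$ is a probability distribution, under which $|\kappa|$ is Poisson with mean $\theta|\omega|$. Integrating \eqref{eq:mix} and comparing coefficients of $C_\kappa(\omega)$ shows that each $Q_\kappa$ is also a probability distribution. Our results rest on the following two lemmas.

\begin{lemma}\label{lem:first}
Let $\kappa\sim\Pi_\omega$ and $\kappa'\sim\Pi_{\omega'}$.
\begin{enumerate}
\item[(i)] If $\omega\le\omega'$, then $\kappa\lest\kappa'$.
\item[(ii)] If $\omega\prec\omega'$, then $\kappa\precst\kappa'$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:second}
Fix partitions $\kappa,\kappa'$, and let $x,x'$ be the sample roots under $Q_\kappa,Q_{\kappa'}$.
\begin{enumerate}
\item[(i)] If $\kappa\le\kappa'$, then $x\lest x'$.
\item[(ii)] If $\kappa\prec\kappa'$, then $T(x')\lest T(x)$.
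\end{enumerate}
\end{lemma}

They are proved in Sections \ref{sec:first} and \ref{sec:second}.

\section{Main Results}

Throughout, $x$ and $x'$ are the sample roots for population roots $\omega$ and $\omega'$, in the same model and with the same dimensions. All statements hold for $\beta=1$ and $\beta=2$.

\begin{theorem}\label{th:mono}
Consider Models B, C and D. If $\omega\le\omega'$, then $x\lest x'$. If also $\omega\ne\omega'$, then
\[
\E\,\varphi(x)<\E\,\varphi(x')
\]
for every bounded measurable $\varphi$ that is non-decreasing in the roots and not almost everywhere constant.
\end{theorem}

\begin{theorem}\label{th:B}
Consider Model B. If $\omega\prec\omega'$, then $x\precst x'$.
\end{theorem}

\begin{theorem}\label{th:C}
Consider Model C, and let $\omega\prec\omega'$.
\begin{enumerate}
\item[(i)] The sample roots can be coupled so that, almost surely,
\[
\prod_{k=j}^p(1+x_k')\le\prod_{k=j}^p(1+x_k)\qquad\text{for all }1\le j\le p .
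\]
\item[(ii)] Suppose that $\beta=2$ or $m_2\ge n+1$. Then $\Prob(x_1>c)\le\Prob(x_1'>c)$ for every $c$.
\end{enumerate}
\end{theorem}

Taking $\varphi$ in Theorem \ref{th:mono} to be the indicator of a rejection region gives the Perlman--Olkin conjecture.

\begin{corollary}\label{cor:PO}
In Models B, C and D, consider a test of size $\alpha\in(0,1)$ that rejects when $g(x)>c$, with $g$ non-decreasing in the roots. Its power is strictly increasing in each population root. This holds, in particular, for all four statistics in \eqref{eq:four}.
\end{corollary}

For the second corollary, consider tests that reject for large values of $\sum_k f(x_k)$, with $f$ non-decreasing. Call such a test {\em concave} if $f$ is concave (Model B), or if $u\mapsto f(e^u-1)$ is concave (Model C). The tests of Wilks and Pillai are concave, with $f(e^u-1)$ equal to $u$ and $1-e^{-u}$ respectively.

\begin{corollary}\label{cor:Schur}
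At every level, the power of a concave test is Schur-concave in $\omega$. Its minimum over $\{|\omega|\ge t\}$ is attained at the single spike $(t,0,\dots,0)$. Its maximum over $\{|\omega|\le t\}$ is attained at $(t/p,\dots,t/p)$.

The power is Schur-convex, and these two alternatives exchange roles, for convex $f$ in Model B, for Roy's test in Model B, and for Roy's test in Model C under the condition of Theorem \ref{th:C}(ii).
\end{corollary}

\begin{remark}\label{rem:LH}
The Lawley--Hotelling test has no such ordering valid at all levels. Let $m_2>n+3$ and $\omega\prec\omega'$ with $\omega\neq\omega'$. Then its power is larger at $\omega$ for some levels and larger at $\omega'$ for others.
\end{remark}

Section \ref{sec:proofs} contains the proofs. The results compare alternatives for a given test; they do not rank different tests. We make no majorization claim for Model D.

\section{Some Example Applications}

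\subsection{Model B: Outage Probability of Line-of-Sight MIMO Channels}

Consider a multiple-input multiple-output (MIMO) channel with $n$ receive and $m_1$ transmit antennas. After normalization its matrix is $\Z$, and $\M$ is the line-of-sight component. With an isotropic Gaussian input, the mutual information is
\[
\mathrm{C}=\ln\det(\I_n+\gamma\Z\Z^\dag)=\sum_k\ln(1+\gamma x_k),\qquad\gamma>0 .
\]
H\"osli, Kim and Lapidoth \cite{HKL} proved that the outage probability $\Prob(\mathrm C\le R)$ decreases in each singular value of $\M$. Theorem \ref{th:B} compares channels with the same line-of-sight power $t=\tr(\M\M^\dag)$. Since $\mathrm C$ is Schur-concave in $x$, the outage probability is Schur-convex in $\omega$. Thus
\[
\Prob_{(t/p,\dots,t/p)}(\mathrm C\le R)\le\Prob_\omega(\mathrm C\le R)\le\Prob_{(t,0,\dots,0)}(\mathrm C\le R)
\]
for every rate $R$, every $\gamma$ and all numbers of antennas. The rank-one channel analyzed in \cite{PMC} is the worst case. For transmission along the strongest eigenmode the rate is an increasing function of $x_1$, and both inequalities are reversed.

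\subsection{Model C: Guaranteed Power of the Multiple Sample Test}

Testing the equality of several Gaussian mean vectors leads to Model C. To choose a sample size, one needs the smallest power over all configurations of means with $|\omega|\ge t$. For the tests of Wilks and Pillai, Corollary \ref{cor:Schur} reduces this to a single-spike calculation.

For Wilks' statistic $L=\sum_k u_k$ the answer is explicit. Under the null hypothesis, $L$ has the law of $L_0=-\sum_{i=1}^n\ln \eta_i$, with independent $\eta_i\sim\mathrm{Beta}(\theta(m_2-i+1),\theta m_1)$; see \cite{And,Jam}. For $\omega=(t,0,\dots,0)$, the partition in \eqref{eq:mix} has one row, whose length $K$ is Poisson with mean $\theta t$. Apply \eqref{eq:flux} below with $\Psi=e^{-hL}$, $h\ge0$. Lengthening the row from $j$ to $j+1$ multiplies $\E e^{-hL}$ by $(\theta N+j)/(\theta N+j+h)$, in agreement with Constantine's moment formula \cite{Con}. Hence
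\begin{equation}\label{eq:guar}
\min_{|\omega|\ge t}\Prob_\omega(L>c)=\Prob\Bigl(L_0+\sum_{j=0}^{K-1}\frac{E_j}{\theta N+j}>c\Bigr),
\end{equation}
where the $E_j$ are standard exponential and all variables on the right are independent.

Now let $m_1/n\to c_1>0$, $m_2/n\to c_2>1$ and $t=n\nu$. The sum in \eqref{eq:guar} tends in probability to $\ln(1+\nu/(c_1+c_2))$. The cumulants of $L_0$ are sums of polygamma values. Those of order $j\ge3$ are $O(n^{2-j})$, and the variance tends to
\[
\sigma^2=\frac1\theta\ln\frac{c_2(c_1+c_2-1)}{(c_2-1)(c_1+c_2)} .
\]
So the minimum power of the level-$\alpha$ test, over alternatives of every rank with $|\omega|\ge n\nu$, tends to
\[
1-\Phi\Bigl(\Phi^{-1}(1-\alpha)-\frac1\sigma\ln\Bigl(1+\frac{\nu}{c_1+c_2}\Bigr)\Bigr),
\]
where $\Phi$ is the standard normal distribution function. For $\beta=2$, this is the expression obtained in \cite{PMC} for one spike.

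\subsection{Model D: Tests of Independence and of Rank}

Pillai's test of independence rejects for large values of $\sum_k\hat\rho_k^2$. By Corollary \ref{cor:PO}, its power is strictly increasing in each $\rho_k$, with no restriction on the level or the dimensions beyond $N\ge n+m_1$.

Next, consider the hypothesis that at most $r$ of the $\rho_k$ are non-zero. The usual tests reject for large values of a non-decreasing function of $\hat\rho_{r+1},\dots,\hat\rho_p$. By Theorem \ref{th:mono}, their null rejection probability increases in each nuisance parameter $\rho_1,\dots,\rho_r$. Given a prior bound $\rho_1\le\bar\rho<1$, the exact size is therefore attained at $\rho_1=\dots=\rho_r=\bar\rho$.

\section{Derivations of Main Results}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:first}}\label{sec:first}

\subsubsection{A Chain that Removes Boxes}

For a partition $\kappa$, write $\ell=\ell(\kappa)$ and define
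\begin{equation}\label{eq:rates}
d_i(\kappa)=\ell_i\prod_{j\ne i}\Bigl(1-\frac{\theta}{\ell_i-\ell_j}\Bigr).
\end{equation}
Since $\ell_i-\ell_{i+1}\ge\theta$, every factor is non-negative. Also, $d_i(\kappa)=0$ exactly when $\kappa-e_i$ is not a partition. Sum the Pieri rule (F2) over all partitions of a given size and use (F1). Comparing coefficients gives
\begin{equation}\label{eq:total}
\sum_i d_i(\kappa)=|\kappa| .
\end{equation}
Consider the continuous-time Markov chain that jumps from $\kappa$ to $\kappa-e_i$ at rate $d_i(\kappa)$.

Let $\omega\neq0$ and $w=\omega/|\omega|$. Under $\Pi_{\omega}$, and given $|\kappa|=k$, the partition $\kappa$ has probability $C_\kappa(w)$. By (F2), one jump takes this law at size $k+1$ to the corresponding law at size $k$. By \eqref{eq:total}, the holding times depend only on the size, and the size evolves as if each box disappeared independently at rate one. Thinning a Poisson variable now shows that
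\begin{equation}\label{eq:thin}
\text{the chain started from }\Pi_{e^\tau\omega}\text{ has law }\Pi_\omega\text{ at time }\tau .
\end{equation}
This is trivially true for $\omega=0$ as well. We next show that two copies of the chain can be coupled so as to preserve either order.

\subsubsection{The Componentwise Order}

Let $\kappa\le\kappa'$ and suppose $\kappa_i=\kappa_i'$. On either side of $\ell_i$, the factor $1-\theta/(\ell_i-\ell_j)$ is decreasing in $\ell_j$. Hence $d_i(\kappa')\le d_i(\kappa)$.

In such a row, remove a box from both partitions at rate $d_i(\kappa')$, and from $\kappa$ alone at rate $d_i(\kappa)-d_i(\kappa')$. In rows with $\kappa_i<\kappa_i'$, let the two chains jump independently. This coupling preserves $\kappa\le\kappa'$.

\subsubsection{The Majorization Order}

Let $\kappa\prec\kappa'$. We claim that, for $1\le j<n$,
\begin{equation}\label{eq:key}
\sum_{i\le j}\kappa_i=\sum_{i\le j}\kappa'_i
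\quad\Longrightarrow\quad
\sum_{i\le j}d_i(\kappa')\le\sum_{i\le j}d_i(\kappa).
\end{equation}
Under this equality, the first $j$ entries of $\kappa'$ majorize those of $\kappa$, and so do the last $n-j$ entries. The same then holds for the two blocks of $\ell(\kappa')$ and $\ell(\kappa)$. Moreover $\kappa'_{j+1}\le\kappa'_j\le\kappa_j$, so that
\[
\lambda=(\kappa_1,\dots,\kappa_j,\kappa'_{j+1},\dots,\kappa'_n)
\]
is a partition of the same size. On $g\ge\theta$, the function $1-\theta/g$ is log-concave and $1+\theta/g$ is log-convex.

For $i\le j$, the rates $d_i(\kappa)$ and $d_i(\lambda)$ differ only through $\prod_{k>j}(1-\theta/(\ell_i-\ell_k))$. This product is Schur-concave in the lower block. Thus $d_i(\lambda)\le d_i(\kappa)$.

For $i>j$, the rates $d_i(\lambda)$ and $d_i(\kappa')$ differ only through $\prod_{k\le j}(1+\theta/(\ell_k-\ell_i))$. This product is Schur-convex in the upper block. Thus $d_i(\kappa')\ge d_i(\lambda)$.

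The three partitions have the same total rate by \eqref{eq:total}. Therefore
\[
\sum_{i\le j}d_i(\kappa')\le\sum_{i\le j}d_i(\lambda)\le\sum_{i\le j}d_i(\kappa),
\]
which proves \eqref{eq:key}.

Now let the two chains jump at the same times. At each jump draw one uniform variable $U$ on $(0,|\kappa|)$. In each chain, remove a box from the first row $j$ for which $\sum_{i\le j}d_i\ge U$. The $j$th partial sum of a partition then drops by one if $U\le\sum_{i\le j}d_i$, and is unchanged otherwise. If the $j$th partial sums of $\kappa$ and $\kappa'$ differ, one jump cannot reverse their order. If they are equal, \eqref{eq:key} shows that the sum for $\kappa$ drops whenever that for $\kappa'$ does. This coupling preserves $\kappa\prec\kappa'$.

\subsubsection{Completing the Proof for Both Orders}

For (i), suppose first that $\omega_k<\omega_k'$ for all $k$. Draw the initial states from $\Pi_{e^\tau\omega}$ and $\Pi_{e^\tau\omega'}$. By Lemma \ref{lem:LLN} in Appendix \ref{app:LLN}, these states, divided by $\theta e^\tau$, converge in probability to $\omega$ and $\omega'$ as $\tau\to\infty$. So they are ordered with probability tending to one. On that event use the coupling above, and otherwise run the chains independently.

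By \eqref{eq:thin}, at time $\tau$ we have a coupling of $\Pi_\omega$ and $\Pi_{\omega'}$. The order fails in it with probability tending to zero. The marginals are fixed, so these couplings have a weak limit point, in which the order holds almost surely. In general, replace $\omega'$ by $\omega'+\varepsilon 1^n$ and let $\varepsilon\to0$.

For (ii), we may assume $t=|\omega|=|\omega'|>0$. Replace $\omega$ by $(1-\varepsilon)\omega+\varepsilon(t/n)1^n$ and $\omega'$ by $(1-\varepsilon)\omega'+\varepsilon te_1$. All partial sums with $j<n$ are then strictly ordered. Draw the two initial states with the same Poisson size, and argue as before. \qed

\subsection{Proof of Lemma \ref{lem:second}}\label{sec:second}

For a positive definite $n\times n$ matrix $\B$, let $\B_{[k]}$ be its leading $k\times k$ block, and put $D_k(\B)=\det\B_{[k]}/\det\B_{[k-1]}$, with $D_1(\B)=B_{11}$. Let $a$ be any rearrangement of $\ell(\kappa)$. Define a law $P_a$ on $\{0<\B<\I_n\}$ by the density proportional to
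\begin{equation}\label{eq:Pa}
\prod_{k=1}^nD_k(\B)^{a_k-\theta(n-k)}\;\det(\B)^{\theta(m_1-n+1)-1}\det(\I_n-\B)^{\theta(m_2-n+1)-1}.
\end{equation}
Average over the eigenvectors and use (F3). This shows that \eqref{eq:Pa} is integrable and that the spectrum $b$ of $\B$ has law $Q_\kappa$, whichever rearrangement was chosen. We are therefore free to bring any row of the partition to the first position. We write $\E_\kappa$ for expectation under $Q_\kappa$.

\subsubsection{Adding One Box}

Let $\mu$ and $\mu-e_i$ be partitions, and let $a$ be a rearrangement of $\ell(\mu)$ with $a_1=\ell_i(\mu)$. Introduce coordinates $(s,\xi,\bS)$ by
\[
\B=\begin{pmatrix}s&\sqrt{s(1-s)}\,\xi^\dag\\ \sqrt{s(1-s)}\,\xi&\bS+(1-s)\xi\xi^\dag\end{pmatrix}
=\begin{pmatrix}0&0\\0&\bS\end{pmatrix}+vv^\dag,
\qquad v=\begin{pmatrix}\sqrt s\\ \sqrt{1-s}\,\xi\end{pmatrix}.
\]
Here $\bS$ is the Schur complement of $B_{11}$. The domain becomes $0<s<1$, $\bS>0$, $\bS+\xi\xi^\dag<\I_{n-1}$, and the Jacobian is $(s(1-s))^{\theta(n-1)}$. We have $D_1(\B)=s$ and $D_k(\B)=D_{k-1}(\bS)$ for $k\ge2$. Also
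\[
\det\B=s\det\bS,\qquad\det(\I_n-\B)=(1-s)\det(\I_{n-1}-\bS-\xi\xi^\dag).
\]
Thus, under $P_a$, the variable $s$ is independent of $(\xi,\bS)$, and
\[
s\sim\mathrm{Beta}(q,\theta m_2),\qquad q=\mu_i+\theta(m_1-i+1)>1 .
\]
Lowering $a_1$ by one gives a rearrangement of $\ell(\mu-e_i)$. This replaces $q$ by $q-1$ and leaves the law of $(\xi,\bS)$ unchanged.

We next compute how the spectrum moves with $s$. Almost surely, $\bS$ has distinct eigenvalues $y_1>\dots>y_{n-1}$ and $\xi$ is not orthogonal to any of its eigenvectors. Then for every $s\in(0,1)$,
\[
b_1>y_1>b_2>\dots>y_{n-1}>b_n .
\]
Let $\chi_\B$ and $\chi_\bS$ be the monic characteristic polynomials. By interlacing,
\begin{equation}\label{eq:V}
\frac{\chi_\bS(z)}{\chi_\B(z)}=\sum_k\frac{V_k}{z-b_k},\qquad
V_k=\frac{\prod_{l}(b_k-y_l)}{\prod_{l\ne k}(b_k-b_l)}>0,\qquad\sum_kV_k=1 .
\end{equation}
The determinant formula for a rank-one perturbation gives
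\[
\chi_\B(z)=(z-1)\chi_\bS(z)+(1-s)\chi_\bS(z)\bigl(1-z\,\xi^\dag(z\I_{n-1}-\bS)^{-1}\xi\bigr).
\]
Hence $(1-s)\partial_s\chi_\B=(z-1)\chi_\bS-\chi_\B$. Evaluating at $z=b_k$ yields $(1-s)\partial_sb_k=(1-b_k)V_k$. Since $u_k=-\ln(1-b_k)$, this says that
\begin{equation}\label{eq:speed}
(1-s)\,\partial_su_k=V_k .
\end{equation}

Suppose that $g\in C^1(0,1)$ and that $g$ and $(1-s)g'$ are bounded. Integration by parts gives
\[
(q+\theta m_2-1)\bigl(\E g(s)-\E g(s_-)\bigr)=\E\bigl[(1-s)g'(s)\bigr],
\]
where $s\sim\mathrm{Beta}(q,\theta m_2)$ and $s_-\sim\mathrm{Beta}(q-1,\theta m_2)$. Let $\Psi(u)$ be smooth and bounded on $[0,\infty)^n$, with bounded gradient. Apply the last identity conditionally on $(\xi,\bS)$ and use \eqref{eq:speed}. We obtain
\begin{equation}\label{eq:flux}
r_i(\mu)\bigl(\E_\mu\Psi-\E_{\mu-e_i}\Psi\bigr)=\E_{P_a}\Bigl[\sum_kV_k\,\partial_k\Psi(u)\Bigr],
\qquad r_i(\mu)=\mu_i-1+\theta(N-i+1).
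\end{equation}
If $\Psi$ is non-decreasing, the right side is non-negative. Whenever $\kappa\le\kappa'$, we can pass from $\kappa$ to $\kappa'$ through partitions by adding single boxes. Part (i) now follows from (F6).

\subsubsection{Moving One Box}

Whenever $\kappa\prec\kappa'$, we can pass from $\kappa$ to $\kappa'$ through partitions by moving single boxes to higher rows \cite[Chapter I, (1.16)]{Mac}. So we may assume $\kappa'=\kappa+e_i-e_j$ with $i<j$. The componentwise maximum $\mu$ of $\kappa$ and $\kappa'$ is a partition, and
\[
\kappa=\mu-e_i,\qquad\kappa'=\mu-e_j .
\]
By (F6), it suffices to prove $\E_{\kappa'}\Psi\le\E_\kappa\Psi$ for $\Psi=\psi(T)$, where $\psi$ is smooth, bounded and non-decreasing, with bounded gradient. Since $\partial_k\Psi=\sum_{l\le k}\partial_l\psi$, we have
\begin{equation}\label{eq:grad}
0\le\partial_1\Psi\le\dots\le\partial_n\Psi .
\end{equation}

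Put $G(b,y)=\sum_kV_k\,\partial_k\Psi(u)\ge0$. With $\ell=\ell(\mu)$, let
\[
a=(\ell_i,\ell_j,\dots),\qquad a^*=(\ell_j,\ell_i,\dots),
\]
where the remaining entries of $\ell$ are in the same order in both. We will prove that
\begin{equation}\label{eq:goal}
\E_{P_a}G\le\E_{P_{a^*}}G .
\end{equation}
This is enough. Indeed $r_i(\mu)>r_j(\mu)>0$, so \eqref{eq:flux} and \eqref{eq:goal} give $\E_\mu\Psi-\E_\kappa\Psi\le\E_\mu\Psi-\E_{\kappa'}\Psi$.

Let $\tilde\bS$ be the Schur complement of $\B_{[2]}$ in $\B$, and let $\tilde y$ be its spectrum, which is empty if $n=2$. The proof of \eqref{eq:goal} has three steps.

\medskip
{\em Step 1: $G$ is non-decreasing in each $y_l$.} Taking $z=y_l$ in \eqref{eq:V} gives $\sum_kV_k/(b_k-y_l)=0$. Also $\partial V_k/\partial y_l=-V_k/(b_k-y_l)$. Therefore
\[
\frac{\partial G}{\partial y_l}=\sum_kV_k\,\frac{\partial_l\Psi-\partial_k\Psi}{b_k-y_l}.
\]
By \eqref{eq:grad} and interlacing, every term is non-negative.

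\medskip
{\em Step 2: $(b,\tilde y)$ has the same law under $P_a$ and $P_{a^*}$.} Conjugate $\B$ by $\diag(\mathbf U,\I_{n-2})$, where $\mathbf U$ is a $2\times2$ orthogonal or unitary matrix. This preserves Lebesgue measure, the spectrum $b$, the matrix $\tilde\bS$, and $D_3,\dots,D_n$. To find the law of $(b,\tilde y)$, we may therefore replace the factor
\[
D_1^{a_1-\theta(n-1)}D_2^{a_2-\theta(n-2)}=(\det\B_{[2]})^{-\theta(n-2)}D_1^{a_1-\theta}D_2^{a_2}
\]
in \eqref{eq:Pa} by its Haar average over $\mathbf U$. By (F3) in dimension two, this average is symmetric in $(a_1,a_2)$.

\medskip
{\em Step 3: the conditional law of $y$ given $(b,\tilde y)$.} Omit the first product in \eqref{eq:Pa} for a moment. The law of $\B^{-1}$ is then invariant under conjugation, and $\bS^{-1}$ and $\tilde\bS^{-1}$ are its trailing principal submatrices. Apply (F4) twice and take reciprocals. Given $(b,\tilde y)$, the vector $y$ has a density of the form
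\[
\prod_{k<l}(y_k-y_l)^{2-\beta}\prod_lh(y_l)
\]
on the box
\[
\max(b_{l+1},\tilde y_l)<y_l<\min(b_l,\tilde y_{l-1}),\qquad1\le l\le n-1 .
\]
Here undefined entries of $\tilde y$ are omitted, and $h>0$ depends on $(b,\tilde y)$.

Now restore the first product. We have $D_1=\prod b_k/\prod y_l$ and $D_2=\prod y_l/\prod\tilde y_k$. The remaining factors are functions of $\tilde\bS$. By invariance under conjugation of the last $n-2$ coordinates, their conditional mean given $(b,y,\tilde y)$ depends only on $\tilde y$. So under $P_a$ the conditional density of $y$ is proportional to
\begin{equation}\label{eq:cond}
\prod_{k<l}(y_k-y_l)^{2-\beta}\prod_lh(y_l)\,y_l^{a_2-a_1+\theta}.
\end{equation}
The interaction term has mixed logarithmic derivatives $(2-\beta)/(y_k-y_l)^2\ge0$, so the FKG inequality (F5) applies to \eqref{eq:cond}.

Passing from $a$ to $a^*$ multiplies \eqref{eq:cond} by the increasing function $\prod_ly_l^{2(\ell_i-\ell_j)}$. By Step 1 and (F5),
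\[
\E_{P_a}[G\mid b,\tilde y]\le\E_{P_{a^*}}[G\mid b,\tilde y].
\]
Integrating with Step 2 proves \eqref{eq:goal}, and hence part (ii). \qed

\subsection{Proof of Theorem \ref{th:mono} (Models B, C and D)}

\subsubsection{Models B and C}

In Model C, use Lemma \ref{lem:first}(i) to couple the partitions in \eqref{eq:mix} so that $\kappa\le\kappa'$. Lemma \ref{lem:second}(i) then gives $x\lest x'$.

For strictness, note that in this coupling
\[
\Prob(\kappa=0,\ \kappa'\ne0)=e^{-\theta|\omega|}-e^{-\theta|\omega'|}=:\delta ,
\]
and $\delta>0$ if $\omega\ne\omega'$. Every non-zero partition is at least $e_1$. Hence, for bounded non-decreasing $\varphi$,
\[
\E\varphi(x')-\E\varphi(x)\ge\delta\,(\E_{e_1}\varphi-\E_0\varphi).
\]
By \eqref{eq:mix}, $Q_{e_1}$ is $Q_0$ weighted by $|b|$. Under the null, $\W=\W_1+\W_2$ is independent of the matrix $\W^{-1/2}\W_1\W^{-1/2}$, whose spectrum is $b$. Thus $\E_0[\tr\W_1\mid b]=N|b|$, and we may weight by $\tr\W_1$ instead. We arrive at
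\begin{equation}\label{eq:strict}
\E\varphi(x')+\delta\,\E_0\varphi\ \ge\ \E\varphi(x)+\delta\,\E_0\Bigl[\varphi\,\frac{\tr\W_1}{nm_1}\Bigr].
\end{equation}

Now let $m_2\to\infty$. Since $\W_2/m_2\to\I_n$, the roots of Model C multiplied by $m_2$ converge in law to those of Model B, jointly with $\W_1$. So $x\lest x'$ in Model B. Inequality \eqref{eq:strict} is a stochastic ordering between two measures of mass $1+\delta$, and it passes to the limit as well.

It remains to show, in both models, that $\varphi$ and $R=\tr\W_1$ have positive covariance under the null. The variable $R$ has a gamma law and is independent of $\W_1/R$. So the roots have the form $Rv$, where $v$ has positive entries and is independent of $R$. Given $v$, the covariance of $\varphi(Rv)$ and $R$ is non-negative. It vanishes only if $\varphi$ is constant on the ray through $v$.

If $\varphi$ is constant on the rays through $v$ and $v'$, the two constants agree, because a large multiple of either vector exceeds the other. Thus zero covariance would make $\varphi$ almost surely constant. The null density is positive, so this is excluded by assumption.

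\subsubsection{Model D}

Canonical correlations are invariant under invertible linear maps of each block. We may therefore take the two data matrices to be $\X=\mathbf A\Y+\mathbf G$ and $\Y$. Here $\mathbf G$ and $\Y$ are independent standard Gaussian matrices of sizes $n\times N$ and $m_1\times N$, and $\mathbf A$ is the $n\times m_1$ diagonal matrix with entries $\sqrt{\omega_k}$.

Let $\mathbf P$ project onto the row space of $\Y$. The $x_k$ are the non-zero eigenvalues of $\X\mathbf P\X^\dag(\X(\I_N-\mathbf P)\X^\dag)^{-1}$. Given $\Y$, this is Model C with $m_2=N-m_1$. Its population roots are the $p$ largest eigenvalues of $\Y^\dag\mathbf A^\dag\mathbf A\Y$. By Weyl's inequality these are non-decreasing in $\omega$, and almost surely their sum is strictly increasing. Apply the result for Model C given $\Y$, take expectations, and use (F6). \qed

\subsection{Proof of Theorems \ref{th:B} and \ref{th:C} (Models B and C)}

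Use Lemma \ref{lem:first}(ii) to couple the partitions in \eqref{eq:mix} so that $\kappa\prec\kappa'$. Lemma \ref{lem:second}(ii) then gives $T(x')\lest T(x)$. This is Theorem \ref{th:C}(i).

As $m_2\to\infty$, the vector $m_2u$ of Model C converges in law to the vector of roots of Model B. We obtain a coupling in Model B with
\[
\sum_{k\ge j}x_k'\le\sum_{k\ge j}x_k\qquad\text{for all }j .
\]
The law of $|x|=\tr\W_1$ depends only on $|\omega|$. Since $|\omega|=|\omega'|$, the inequality for $j=1$ is almost surely an equality. Hence $x\prec x'$, which proves Theorem \ref{th:B}.

For Theorem \ref{th:C}(ii), let $\lambda\in\R^n$ be the spectrum of $\W_1$, and let $c>0$. By the invariance of $\W_2$,
\[
\Prob(x_1\le c\mid\W_1)=\Prob\bigl(\W_2\ge c^{-1}\diag\lambda\bigr)
=\int_{\mathbf V\ge0}\pi\bigl(\mathbf V+c^{-1}\diag\lambda\bigr)\,d\mathbf V=:H(\lambda),
\]
where $\pi(\mathbf V)\propto\det(\mathbf V)^{\theta(m_2-n+1)-1}e^{-\theta\tr\mathbf V}$ is the Wishart density on the positive cone. Under our assumption the exponent of the determinant is non-negative, so $\pi$ is log-concave. Marginals of log-concave functions are log-concave \cite{Pre}. Thus $H$ is log-concave and symmetric, and therefore Schur-concave. Theorem \ref{th:B} gives $\E H(\lambda')\le\E H(\lambda)$, as required. \qed

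\subsection{Proof of Corollary \ref{cor:Schur} and Remark \ref{rem:LH}}

We use two standard facts \cite[Chapter 4]{MOA}. First, $x\prec x'$ implies $x_1\le x_1'$ and $\sum f(x_k)\le\sum f(x_k')$ for convex $f$. Second, $T(x')\le T(x)$ implies $\sum g(u_k')\le\sum g(u_k)$ for non-decreasing concave $g$. With Theorems \ref{th:B} and \ref{th:C}, these give the Schur properties. The extremal statements follow from Theorem \ref{th:mono} and from
\[
(t/p,\dots,t/p)\prec\omega\prec(t,0,\dots,0)\qquad\text{when }|\omega|=t .
\]

For the remark, the Lawley--Hotelling statistic has the law of $\sum_k\lambda_k\zeta_k$. Here $\lambda$ is the spectrum of $\W_1$, and the $\zeta_k=(\W_2^{-1})_{kk}$ are exchangeable, square integrable and independent of $\lambda$. The mean depends only on $|\omega|$. The second moment equals
\[
\E[\zeta_1\zeta_2]\;\E(\tr\W_1)^2+\tfrac12\E(\zeta_1-\zeta_2)^2\;\E\tr(\W_1^2).
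\]
Expanding the Gaussian moments shows that $\E\tr(\W_1^2)$ is $\sum_k\omega_k^2$ plus a function of $|\omega|$. So the laws under $\omega$ and $\omega'$ are different but have the same mean. Their distribution functions must therefore cross. \qed

\appendix

\section{Statement and Proof of Lemma \ref{lem:LLN}}\label{app:LLN}

This law of large numbers is known in greater generality \cite{KOO}. We include a short proof, following the argument given for Schur polynomials in \cite{CM}.

\begin{lemma}\label{lem:LLN}
If $\kappa\sim\Pi_{L\omega}$, then $\kappa/(\theta L)\to\omega$ in probability as $L\to\infty$.
\end{lemma}

\begin{proof}
Assume $\omega\ne0$ and put $w=\omega/|\omega|$. The size is Poisson with mean $\theta L|\omega|$. So it suffices to show that $\kappa/k\to w$ as $k\to\infty$, under the law $C_\kappa(w)$ on partitions of size $k$.

Put $v=\kappa/k$, and let $c_\kappa$ be the coefficient of the monomial $w^\kappa$ in $C_\kappa(w)$. Since $w$ is ordered, (F1) shows that every monomial in $C_\kappa(w)$ is at most $w^\kappa$. Hence $C_\kappa(w)\le C_\kappa(1^n)w^\kappa$. Also $c_\kappa v^\kappa\le C_\kappa(v)\le1$. By Pinsker's inequality,
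\[
C_\kappa(w)\le\frac{C_\kappa(1^n)}{c_\kappa}\,\frac{w^\kappa}{v^\kappa}
\le\frac{C_\kappa(1^n)}{c_\kappa}\exp\Bigl(-\frac k2\|v-w\|_1^2\Bigr).
\]
For fixed $n$, the prefactor is polynomially bounded in $k$ by (F1), and there are at most $(k+1)^n$ partitions. The claim follows.
\end{proof}

\section{Useful Formulas}\label{app:facts}

The zonal polynomials are the Jack polynomials with parameter $1/\theta$.

\begin{itemize}
\item[(F1)] {\em Basic properties} \cite[Section VI.10]{Mac}, \cite{KS}. The $C_\kappa$ are linearly independent, symmetric and homogeneous of degree $|\kappa|$, and $\sum_{|\kappa|=k}C_\kappa(w)=|w|^k$. Each $C_\kappa$ is a non-negative combination of monomials whose ordered exponents are majorized by $\kappa$. The coefficient $c_\kappa$ of $w^\kappa$ is positive, and
\[
\frac{C_\kappa(1^n)}{c_\kappa}=\prod_{i<j}\frac{(\theta(j-i+1))_{\kappa_i-\kappa_j}}{(\theta(j-i))_{\kappa_i-\kappa_j}} .
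\]

\item[(F2)] {\em Pieri rule} \cite{Las}, \cite[Section VI.10]{Mac}. With $d_i$ as in \eqref{eq:rates},
\[
(|\kappa|+1)\,|w|\,C_\kappa(w)=\sum_id_i(\kappa+e_i)\,C_{\kappa+e_i}(w),
\]
where the sum is over those $i$ for which $\kappa+e_i$ is a partition. The number $d_i(\mu)$ is the generalized binomial coefficient $\binom{\mu}{\mu-e_i}$.

\item[(F3)] {\em Spherical functions} \cite[Chapters XI and XIV]{FK}. Let $\B$ be positive definite, and let $d\mathbf U$ be Haar probability measure on the orthogonal group ($\beta=1$) or the unitary group ($\beta=2$). The integral
\[
\int\prod_{k=1}^nD_k(\mathbf U\B\mathbf U^\dag)^{a_k-\theta(n-k)}\,d\mathbf U
\]
is symmetric in $a\in\R^n$. For $a=\ell(\kappa)$ it equals $C_\kappa(b)/C_\kappa(1^n)$, where $b$ is the spectrum of $\B$.

\item[(F4)] {\em Spectra of corners} \cite{Ner}. For a conjugation-invariant random matrix with simple spectrum, the spectra of successive nested principal submatrices form a Markov chain. Its transition density from $\lambda\in\R^k$ to $\lambda'\in\R^{k-1}$ is supported on interlacing vectors, and equals a constant times
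\[
\prod_{i<j}(\lambda'_i-\lambda'_j)\prod_{i<j}(\lambda_i-\lambda_j)^{1-\beta}\prod_{i,j}|\lambda_i-\lambda'_j|^{\theta-1}.
\]

\item[(F5)] {\em FKG inequality} \cite{KR}. Let $\pi$ be a smooth positive probability density on an open box, with $\partial_k\partial_l\ln\pi\ge0$ for $k\ne l$. Then $\E[gh]\ge\E g\,\E h$ for all non-negative non-decreasing $g$ and $h$.

\item[(F6)] {\em Strassen's theorem} \cite{KKO}. For random vectors, $X\lest X'$ holds if and only if $\E\varphi(X)\le\E\varphi(X')$ for all bounded continuous non-decreasing $\varphi$. By mollification, it is enough to take $\varphi$ smooth with bounded gradient.
\end{itemize}

\end{document}
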